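\documentclass[oneside,a4paper,12pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{gray}[thm]{Grayson's theorem}
\newtheorem{sturm}[thm]{Sturm--Angenent theorem}
\newtheorem{mink}[thm]{Minkowski-type inequality}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Long geodesics and a reverse Pu inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth centrally symmetric convex surface of area $A$ has a simple closed geodesic of length at least $\sqrt{\pi A}$. The bound is sharp. Without convexity there is no such bound with any constant: a sphere may have arbitrarily large area and only three simple closed geodesics, all of them short.
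\end{abstract}

\section{Introduction}

Akopyan and Petrunin \cite{AP} showed that the isosceles tetrahedra are the only convex surfaces whose simple closed geodesics have unbounded lengths. In particular, a smooth convex surface has a longest simple closed geodesic. In this note we estimate its length $\ell_{\max}$ from below.

A smooth Riemannian $2$-sphere will be called \emph{symmetric} if it comes with an isometric involution without fixed points. A curve is \emph{symmetric} if this involution maps it to itself. Smooth centrally symmetric convex surfaces are the main examples.

\begin{thm}\label{main}
Any symmetric sphere $\Sigma$ with Gauss curvature $K\ge0$ has a symmetric simple closed geodesic $\gamma$ such that
\[(\length\gamma)^2\ge\pi\cdot\area\Sigma.\]
If $K$ is positive and not constant, then $\gamma$ can be chosen so that the inequality is strict.
\end{thm}

The round sphere gives equality. Equivalently, a non-negatively curved projective plane of area $A$ has a one-sided simple closed geodesic of length \emph{at least} $\sqrt{\pi A/2}$. Pu's inequality \cite{Pu} provides such a geodesic of length \emph{at most} the same number.

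Pu's inequality needs no assumption on curvature. For the reverse inequality the situation is different.

\begin{thm}\label{example}
There are symmetric spheres of arbitrarily large area which have exactly three simple closed geodesics, each of length less than $7$.
\end{thm}

The inequality $\ell_{\max}^2\ge\pi\cdot\area\Sigma$ was discovered by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS}. They proved it, without symmetry, under the pinching condition $\min K/\max K>(4+\sqrt7)/8\approx0.83$, and pointed out that they had no counterexample even far from the round metric. Theorem~\ref{example} supplies one. Theorem~\ref{main} removes the pinching completely for symmetric convex surfaces.

The earlier bounds for $K\ge0$ pass through the diameter and are not sharp. Calabi and Cao \cite{CC} obtained the constant $\pi/2$ in place of $\pi$. The recent isodiametric estimates of Stehl\'ik \cite{St} lead to $6/\pi$ in general, and to $48/(5\pi)$ in the symmetric case. We do not know whether the constant $\pi$ is valid for all convex surfaces without symmetry.

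Our proof does not use the dynamics of the geodesic flow. The curve shortening flow turns the great circles into a system of ``lines'', none of which is noticeably longer than $\ell_{\max}$. A measure on the space of lines produces a Codazzi tensor. An inequality of Minkowski type bounds the integral of its determinant from above, in terms of $\ell_{\max}^2/\area\Sigma$. For a well chosen measure we bound the same integral from below, by computing the Euler number of the unit tangent bundle over the space of lines.

\section{An overview of the tools}

Until Section~\ref{hidden} we fix an oriented symmetric sphere $\Sigma$ with $K\ge0$. We denote by $A$ its area, by $a$ the involution, and by $J$ the rotation of tangent vectors by $\frac\pi2$. The quotient $\Sigma/a$ is diffeomorphic to the projective plane. So we can identify $\Sigma$, as a smooth manifold, with the unit sphere in such a way that $a$ is the antipodal map. In particular, $a$ reverses the orientation.

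\subsection*{Symmetric curves}

On a symmetric simple closed curve of length $L$, the involution acts as the shift by $L/2$. It exchanges the two sides of the curve. Hence the curve bisects the area, and its geodesic curvature $\kappa$ is \emph{antiperiodic}; that is, $\kappa(s+L/2)=-\kappa(s)$.

Suppose that a closed geodesic is a $C^1$-limit of symmetric simple closed curves. Then it is symmetric and simple as well. Indeed, it has no transversal self-intersections, so it runs $k\ge1$ times along a simple closed geodesic. A simple closed curve in an annulus goes around it at most once; therefore $k=1$.

\subsection*{Curve shortening}

Under the curve shortening flow, each point of a curve moves with velocity equal to the curvature vector. The solution is unique, it depends smoothly on the initial curve, and its length does not increase. We need the following two results, proved in \cite{Gr} and \cite{An}.

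\begin{gray}\label{grayson}
Under this flow, a smooth simple closed curve in a closed surface remains simple. Either it shrinks to a point in finite time, or it exists for all time and its geodesic curvature converges uniformly to zero.
\end{gray}

\begin{sturm}\label{sturm}
Let $f$ be a nonzero solution of a homogeneous linear parabolic equation of second order on the circle, with smooth coefficients. For $t>0$, the number of zeros of $f(\cdot,t)$ is finite and non-increasing. It drops when $t$ passes a moment at which $f$ has a multiple zero.
\end{sturm}

\subsection*{Moving frame}

Let $p\colon S\Sigma\to\Sigma$ be the unit tangent bundle. At $v\in S\Sigma$ consider the standard forms $\omega_1=\langle dp,v\rangle$, $\omega_2=\langle dp,Jv\rangle$ and $\omega_3=\langle\nabla v,Jv\rangle$. They satisfy
\[d\omega_1=\omega_3\wedge\omega_2,\qquad d\omega_2=\omega_1\wedge\omega_3,\qquad d\omega_3=-K\,\omega_1\wedge\omega_2.\]
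We orient $S\Sigma$ by $\omega_1\wedge\omega_2\wedge\omega_3$.

\subsection*{Codazzi tensors}

A smooth field $B$ of linear operators on the tangent planes will be called a \emph{Codazzi tensor} if
\[d^\nabla B:=(\nabla_{e_1}B)e_2-(\nabla_{e_2}B)e_1=0,\]
where $e_1,e_2$ is a positive orthonormal frame. We do not require $B$ to be self-adjoint. The identity $I$ is an example. We say that $B$ is \emph{invariant} if it commutes with the differential $a_*$.

The \emph{mixed determinant} $D$ is the symmetric bilinear form defined by
\[\det(B+C)=\det B+2D(B,C)+\det C.\]
For a vector field $Y$ and any operator field $B$, the differential of the $1$-form $\det(Y,B\,\cdot\,)$ is $2D(B,\nabla Y)+\det(Y,d^\nabla B)$ times the area form. By the Stokes formula, $B$ is a Codazzi tensor if and only if
\begin{equation}\label{weak}
\int_\Sigma D(B,\nabla Y)=0\quad\text{for all }Y.
\end{equation}
Since $d^\nabla(\nabla Y)=-K\cdot JY$, the same computation for $B=\nabla Y$ gives Bochner's formula
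\begin{equation}\label{bochner}
2\int_\Sigma\det\nabla Y=\int_\Sigma K|Y|^2.
\end{equation}

\begin{mink}\label{minkowski}
Let $B$ be an invariant Codazzi tensor, and let $2c$ be the mean value of $\tr B$. Then there is a vector field $Y$ such that $\dive Y=\tr B-2c$ and
\[2\int_\Sigma\det B+\int_\Sigma K|Y|^2\le 2c^2A.\]
\end{mink}

On the round sphere this is a form of Minkowski's inequality between area and mean width. For polyhedra, it corresponds to the signature of Thurston's area form \cite{Th}. The use of Bochner's formula in such inequalities is well known; see \cite{SH}.

\begin{proof}
Write $B=fI+gJ+B_0$, where $B_0$ is self-adjoint and traceless. The function $g$ changes sign under $a$, so its integral vanishes. Solve the equations $\Delta\varphi=2(f-c)$ and $\Delta\psi=2g$, and set $Y=\nabla\varphi+J\nabla\psi$. Then $B-cI-\nabla Y$ is self-adjoint and traceless, so its determinant is non-positive. By \eqref{weak} and \eqref{bochner},
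\[0\ge\int_\Sigma\det(B-cI-\nabla Y)=\int_\Sigma\det B-c^2A+\frac12\int_\Sigma K|Y|^2.\qedhere\]
\end{proof}

\section{Short lines}

A \emph{system of lines} is a family $\LL$ of oriented symmetric simple closed curves in $\Sigma$, closed under reversal of orientation, with the following two properties.
\begin{itemize}
\item The tangent lifts of the curves are the fibers of a smooth circle bundle $S\Sigma\to\LL$, and $\LL$ is a $2$-sphere.
\item For any nonzero vector in $T_\gamma\LL$, the normal component of the corresponding variation of $\gamma$ has exactly two zeros.
\end{itemize}
The great circles form such a system. Denote by $L_0$ their maximal length in the metric of $\Sigma$.

\begin{lem}\label{lines}
Among the symmetric simple closed geodesics of length at most $L_0$ there is a longest one; denote its length by $\ell$. For any $\eps>0$, there is a system of lines which are all shorter than $\ell+\eps$.
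\end{lem}

The idea of shortening all lines of a projective plane simultaneously was used, for the round metric, by Hsu \cite{Hs}.

\begin{proof}
Apply the curve shortening flow to all great circles. By uniqueness, the curves stay symmetric. They bisect the area, so their lengths are bounded away from zero and they cannot shrink to points. By Grayson's theorem (\ref{grayson}), each curve exists for all time and converges, along a subsequence, to a closed geodesic. As we saw above, this geodesic is symmetric and simple.

Thus the set of geodesics in the lemma is not empty. It is compact by the same observation, so $\ell$ is defined. Each curve eventually becomes shorter than $\ell+\eps$. Since lengths do not increase and the family is compact, at some moment this holds for all the curves.

It remains to check that at every moment we have a system of lines. Take a nonzero variation of a great circle among great circles. Its normal component $f$ evolves by the linearized equation
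\[f_t=f_{ss}+(\kappa^2+K)f.\]
Initially $f$ has two simple zeros. It stays antiperiodic, so it always has at least two zeros. By Theorem~\ref{sturm}, it always has exactly two zeros, and both are simple.

Let $Q$ be the manifold of oriented great circles with a marked point. Consider the map $Q\to S\Sigma$ given by the unit tangent vector of the evolved curve at the evolved point. A nonzero vector in the kernel of its differential would produce a multiple zero of some $f$. Hence this map is a covering. It is homotopic to a diffeomorphism, so it is a diffeomorphism.
\end{proof}

\subsection*{The parallel field}

Fix a system of lines $\LL$. Let $X$ be the vector field on $S\Sigma$ that generates the unit-speed motion along the lines, so
\[\omega_1(X)=1,\qquad\omega_2(X)=0,\qquad\omega_3(X)=\kappa.\]
On a line of length $L$ set
\[\beta(s)=-\frac12\int_s^{s+L/2}\kappa.\]
This is the antiperiodic primitive of $\kappa$. It defines a smooth real function on $S\Sigma$, and $\beta(-v)=\beta(v)$. The unit vector
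\[\xi(v)=\cos\beta\cdot v-\sin\beta\cdot Jv\]
is parallel along each line, and $\xi(a_*v)=a_*\xi(v)$. Consider the form
\[\alpha=\langle\nabla\xi,J\xi\rangle=\omega_3-d\beta;\]
it vanishes on $X$.

Any $1$-form $z$ that vanishes on $X$ defines, for each line $\gamma$, a closed curve $z(s)$ in the plane $T^*_\gamma\LL$. The velocity $z'$ of this curve is given by the form $i_Xdz$. For $\eta=\omega_2$ and $\alpha$ we get
\[\eta'=\omega_3-\kappa\,\omega_1,\qquad\alpha'=-K\eta.\]
Note that $\eta\wedge\eta'\wedge\omega_1=\omega_1\wedge\omega_2\wedge\omega_3$. We orient $\LL$ so that $\eta\wedge\eta'>0$.

The map $a_*$ preserves each fiber of $S\Sigma\to\LL$ and changes the signs of $\omega_2$, $\omega_3$ and $\beta$. Hence the curves $\eta$ and $\alpha$ are antiperiodic. The value of $\eta(s)$ on a vector in $T_\gamma\LL$ is the normal component of the corresponding variation. Therefore $\eta$ goes around the origin exactly once, and $\eta(s)\wedge\eta(t)>0$ for $s<t<s+L/2$. Since $K\ge0$, for the same $s$ and $t$ we have
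\begin{equation}\label{convex}
\alpha'(s)\wedge\alpha'(t)\ge0.
\end{equation}
In other words, $\alpha$ is a centrally symmetric convex curve, possibly degenerate.

Further, $\alpha(s)=\frac12\int_s^{s+L/2}K\eta$, and so $\eta\wedge\alpha\ge0$. Let $V$ be the generator of rotations of the circles $S_q\Sigma$. Since $\eta(V)=0$ and $\eta'(V)=1$, we have $\eta\wedge\alpha=\alpha(V)\cdot\eta\wedge\eta'$. Hence $\alpha(V)\ge0$. This means that while $v$ makes a half-turn in $S_q\Sigma$, the vector $\xi(v)$ makes a weakly monotone half-turn in the same direction. Consequently,
\begin{equation}\label{monotone}
\det(u,v)\cdot\det\bigl(\xi(u),\xi(v)\bigr)\ge0\quad\text{for all }u,v\in S_q\Sigma,
\end{equation}
and for each $u$ the inequality is strict for some $v$.

\section{Periods}

The \emph{period} of an operator field $B$ along a line $\gamma\in\LL$ is defined by
\[U_B(\gamma)=\oint_\gamma\langle B\gamma',\xi\rangle\,ds.\]
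For example, $U_I=\oint\cos\beta\,ds$, so $|U_I(\gamma)|\le\length\gamma$. Let us call $B$ \emph{positive} if $\langle Bv,\xi(v)\rangle>0$ for all $v\in S\Sigma$.

Most of the work in Theorem~\ref{main} is done by the next statement.

\begin{lem}\label{key}
If $B$ is a positive invariant Codazzi tensor, then
\[\pi\int_\Sigma\det B\le\max_\LL U_B^2.\]
\end{lem}

If $I$ were positive, this would give the required inequality at once. We have no bound on $\beta$ that would ensure it; the next section gets around this difficulty.

For a closed curve $z$ in a real or complex plane with an area form, set $[z]=\oint z\wedge dz$. In the real case this is twice the signed area. It does not change under translations of $z$. In the proof we express both $\int\det B$ and the Euler number of $S\Sigma\to\LL$ as integrals of such areas over $\LL$, and compare the integrands.

The first claim is a variation on Weinstein's computation of the volume of Zoll manifolds \cite{We}.

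\begin{clm}\label{euler}
There is $e=\pm2$ with the following property. Let $\theta$ be a complex $1$-form on $S\Sigma$ that has the same integral $c$ over all fibers of $S\Sigma\to\LL$. Then $i_Xd\theta$ is the velocity of a closed curve $z$ in each plane $T^*_\gamma\LL\otimes\mathbb C$, and
\[\int_{S\Sigma}\theta\wedge d\theta=e\cdot c^2-\int_\LL[z].\]
\end{clm}

\begin{proof}
The field $L\cdot X$ generates a free action of $\mathbb R/\mathbb Z$. Choose a connection form $\theta_0$ with integral $1$ over the fibers. The form $d\theta_0$ is pulled back from $\LL$, and $e=\int\theta_0\wedge d\theta_0$ is the Euler number of the bundle, up to sign. Since $H_1(S\Sigma)=\mathbb Z_2$, we have $e=\pm2$.

The form $\theta-c\,\theta_0$ has zero integrals over the fibers. Hence there is a smooth function $h$ such that $z=\theta-c\,\theta_0-dh$ vanishes on $X$. Then $z'=i_Xd\theta$. By the Stokes formula,
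\[\int\theta\wedge d\theta=e\cdot c^2+2c\int z\wedge d\theta_0+\int z\wedge dz.\]
Contracting with $X$, we see that $z\wedge d\theta_0=0$ and $z\wedge dz=-z\wedge z'\wedge\omega_1$.
\end{proof}

The second claim belongs to plane geometry. In it all functions are smooth, and antiperiodic means $f(t+1)=-f(t)$.

\begin{clm}\label{plane}
Let $\alpha$ be an antiperiodic plane curve such that $\alpha'(s)\wedge\alpha'(t)\ge0$ for $s<t<s+1$. Let $y$ be an antiperiodic function, and let $x'\ge0$ be a $1$-periodic function with $\int_0^2x'=1$. Set $w=\int_0^2\alpha y'$, and define closed curves on $[0,2]$ by
\[P'=\alpha x',\qquad T=P+yw,\qquad R'=wx'-\alpha y'.\]
Then
\[[T]-[R]\ge[P]\ge0.\]
\end{clm}

\begin{proof}
Write $\alpha_t=\alpha(t)$. For $s<t<s+1$ we have
\[2\,\alpha_s\wedge\alpha_t=(\alpha_t-\alpha_s)\wedge(\alpha_{s+1}-\alpha_t)\ge0.\]
We may take $P(s)=-\frac12\int_s^{s+1}\alpha x'$. Then $P\wedge P'\ge0$, and so $[P]\ge0$.

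Set $x(t)=\int_0^tx'$ and $Z(t)=\int_0^t\alpha y'$. Note that $Z(t+1)=Z(t)+\frac12w$, and we may take $R=xw-Z$. Integration by parts gives
\[[T]=[P]+2\int_0^2(w\wedge y\alpha)\,x',\qquad
[R]=2\int_0^2(w\wedge Z)\,x'+\int_0^2Z\wedge Z'.\]
Therefore
\[[T]-[R]-[P]=\int_0^2G\,x',\quad\text{where}\quad
G=2\,w\wedge(y\alpha-Z)-\int_0^2Z\wedge Z'.\]
The function $G$ is $1$-periodic and does not depend on $x'$. The left-hand side does not depend on the choice of the origin of the parameter, and the identity holds for every admissible $x'$. Hence $G$ does not depend on this choice either. So it is sufficient to show that $G(0)\ge0$.

We have
\[y(0)=-\frac12\int_0^1y',\qquad w=2\int_0^1\alpha y',\qquad\int_0^2Z\wedge Z'=2\int_0^1Z\wedge Z'.\]
Substituting, we get
\[G(0)=2\iint\limits_{0<r<s<1}(\alpha_0\wedge\alpha_r+\alpha_0\wedge\alpha_s-\alpha_r\wedge\alpha_s)\,y'(r)\,y'(s)\,dr\,ds.\]
Since $\alpha_1=-\alpha_0$, the expression in parentheses equals
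\[(\alpha_r-\alpha_0)\wedge(\alpha_1-\alpha_s)=\int_0^r\!\!\int_s^1\alpha'(\sigma)\wedge\alpha'(\tau)\,d\tau\,d\sigma.\]
Changing the order of integration, we obtain
\[G(0)=\iint\limits_{0<\sigma<\tau<1}\bigl(y(\tau)-y(\sigma)\bigr)^2\cdot\alpha'(\sigma)\wedge\alpha'(\tau)\,d\sigma\,d\tau\ge0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Write $U=U_B$; it is a smooth positive function on $\LL$. Consider the forms $\lambda=\langle B\,dp,\xi\rangle$ and $\nu=\langle B\,dp,J\xi\rangle$ on $S\Sigma$. Since $\nabla\xi=\alpha\cdot J\xi$, the Codazzi equation gives
\[d\lambda=\alpha\wedge\nu,\qquad d\nu=\lambda\wedge\alpha.\]
Along each line set $x'=\lambda(X)/U$ and $y'=\nu(X)/U$. Since $B$ is positive, $x'>0$; also $\oint x'=1$. Since $B$ is invariant, $x'$ has period $L/2$ and $y'$ is antiperiodic. Let $y$ be the antiperiodic primitive of $y'$, and let $P'=\alpha x'$.

First apply Claim~\ref{euler} to $\theta=\nu$. Here $c=0$ and $i_Xd\nu=U\cdot P'$. Further,
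\[\nu\wedge d\nu=-\lambda\wedge\nu\wedge\alpha=-\det B\cdot\omega_1\wedge\omega_2\wedge\alpha.\]
The integral of $\alpha$ over each circle $S_q\Sigma$ is $2\pi$. Therefore
\begin{equation}\label{first}
2\pi\int_\Sigma\det B=\int_\LL U^2\cdot[P].
\end{equation}

Next apply the same claim to $\theta=(\lambda+i\nu)/U$; this time $c=1$. Put $w=dU/U$. Then
\[d\theta=-(w+i\alpha)\wedge\theta,\]
and so $\theta\wedge d\theta=0$. It follows that $\int_\LL[z]=e$, where
\[z'=i_Xd\theta=(w+i\alpha)(x'+iy').\]
We can write $z=R+iT$, where $R'=wx'-\alpha y'$ and $T=P+yw$. The real part of $[z]$ is $[R]-[T]$. Hence
\begin{equation}\label{second}
\int_\LL\bigl([T]-[R]\bigr)=-e\le2.
\end{equation}

The curve $R$ is closed, so $w=\oint\alpha y'$. By \eqref{convex}, we can apply Claim~\ref{plane} in each plane $T^*_\gamma\LL$, after rescaling the parameter. Together with \eqref{second}, it shows that $[P]\ge0$ and $\int_\LL[P]\le2$. Now \eqref{first} implies the lemma.
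\end{proof}

\section{Measures on lines}

In this section a \emph{measure} means a smooth positive $2$-form $\mu$ on $\LL$ with integral~$1$. Pull it back to $S\Sigma$ and define the function $\rho>0$ by $\mu\wedge\omega_1=\rho\cdot\omega_1\wedge\omega_2\wedge\omega_3$. For $u\in T_q\Sigma$ set
\[B_\mu u=\int_{S_q\Sigma}\langle u,Jv\rangle\cdot J\xi(v)\cdot\rho(v)\,dv.\]

\begin{lem}\label{crofton}
The field $B_\mu$ is a positive invariant Codazzi tensor. For any operator field $C$ we have
\begin{equation}\label{pairing}
2\int_\Sigma D(B_\mu,C)=\int_\LL U_C\cdot\mu.
\end{equation}
\end{lem}

\begin{proof}
Consider the operator $u\mapsto\langle u,Jv\rangle J\xi(v)$. In the basis $v,Jv$ one sees that twice its mixed determinant with $C$ is $\det(Cv,J\xi)=\langle Cv,\xi\rangle$. Integrating over $S\Sigma$ with the weight $\rho$, we get \eqref{pairing}.

Since $\xi$ is parallel along the lines, $U_{\nabla Y}=\oint d\langle Y,\xi\rangle=0$ for any vector field $Y$. By \eqref{weak} and \eqref{pairing}, $B_\mu$ is a Codazzi tensor. It is invariant because $a_*$ preserves $\rho$, commutes with $\xi$ and anticommutes with $J$. Finally, for a unit vector $u$, inequality \eqref{monotone} gives
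\[\langle B_\mu u,\xi(u)\rangle=\int_{S_q\Sigma}\det(v,u)\cdot\det\bigl(\xi(v),\xi(u)\bigr)\cdot\rho(v)\,dv>0.\qedhere\]
\end{proof}

Denote by $U_\mu$ the period of $B_\mu$, and set
\[E(\mu,\tilde\mu)=2\int_\Sigma D(B_\mu,B_{\tilde\mu})=\int_\LL U_\mu\cdot\tilde\mu.\]
This expression is symmetric, linear in each argument, and positive.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\ell$ be as in Lemma~\ref{lines}. Take a system of lines shorter than $\ell+\eps$. For a measure $\mu$, let $2c$ be the mean value of $\tr B_\mu$. Formula \eqref{pairing} with $C=I$ gives
\begin{equation}\label{trace}
2cA=\int_\LL\Bigl(\oint\cos\beta\,ds\Bigr)\mu.
\end{equation}
By the Minkowski-type inequality (\ref{minkowski}),
\begin{equation}\label{upper}
E(\mu,\mu)+\int_\Sigma K|Y|^2\le2c^2A\le\frac{(\ell+\eps)^2}{2A},
\end{equation}
where $\dive Y=\tr B_\mu-2c$. In particular, $E_*=\sup_\mu E(\mu,\mu)$ is a finite positive number. Let us show that
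\begin{equation}\label{lower}
E_*\ge\frac\pi2.
\end{equation}

Fix a small $t>0$, and choose $\mu$ with $E(\mu,\mu)\ge E_*-t^2$. For any measure $\tilde\mu$, the combination $(1-t)\mu+t\tilde\mu$ is also a measure. Therefore
\[E_*\ge(1-t)^2(E_*-t^2)+2t(1-t)\int_\LL U_\mu\cdot\tilde\mu.\]
Concentrating $\tilde\mu$ near a maximum point of $U_\mu$, we get
\[\max_\LL U_\mu\le\frac{(2-t)E_*+t}{2(1-t)}.\]
On the other hand, by Lemmas~\ref{key} and \ref{crofton},
\[\frac\pi2(E_*-t^2)\le\pi\int_\Sigma\det B_\mu\le\max_\LL U_\mu^2.\]
As $t\to0$, we obtain $\frac\pi2E_*\le E_*^2$, which proves \eqref{lower}. Since $\eps$ is arbitrary, \eqref{upper} and \eqref{lower} imply that $\ell^2\ge\pi A$.

Now assume that $K>0$ and $\ell^2=\pi A$; we have to show that $K$ is constant. For each $n$, choose a system $\LL_n$ of lines shorter than $\ell+\frac1n$, and a measure $\mu_n$ on it with $E(\mu_n,\mu_n)>\frac\pi2-\frac1n$. By \eqref{upper}, the corresponding fields $Y_n$ converge to zero in $L^2$, and $2|c_n|A\to\ell$. Denote by $\sigma_n$ the sign of $c_n$. By \eqref{trace},
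\[\int_{\LL_n}\Bigl(\oint(1-\sigma_n\cos\beta)\,ds\Bigr)\mu_n\to0.\]
The integrand is non-negative. Given a smooth function $h$ on $\Sigma$, apply \eqref{pairing} with $C=hI$. We get
\begin{align*}
\int_{\LL_n}\Bigl(\oint h\,ds\Bigr)\mu_n
&=\sigma_n\int_\Sigma h\cdot\tr B_{\mu_n}+o(1)\\
&=2|c_n|\int_\Sigma h-\sigma_n\int_\Sigma\langle\nabla h,Y_n\rangle+o(1)
\ \longrightarrow\ \frac\ell A\int_\Sigma h.
\end{align*}

We finish in the manner of Pu \cite{Pu}. By uniformization of $\Sigma/a$, we can choose $h>0$ so that multiplication of the metric by $h^2$ turns $\Sigma$ into the unit round sphere with the antipodal map $a$. Then $\int h^2=4\pi$, and $\oint h\,ds\ge2\pi$ for any symmetric closed curve. Hence
\[2\pi\le\frac\ell A\int_\Sigma h\le\frac\ell A\sqrt{4\pi A}=2\pi.\]
We have equality in the Cauchy--Schwarz inequality. Thus $h$ is constant, and so is $K$.
\end{proof}

Since no bounds on the curvature were needed apart from its sign, the inequality passes to singular surfaces.

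\begin{cor}
Let $\Sigma$ be the boundary of an arbitrary centrally symmetric convex body in $\mathbb R^3$. Then $\Sigma$ has a closed quasigeodesic of length at least $\sqrt{\pi\cdot\area\Sigma}$ which is a limit of simple closed geodesics on smooth convex surfaces converging to $\Sigma$.
\end{cor}

\begin{proof}
Approximate $\Sigma$ by smooth centrally symmetric convex surfaces $\Sigma_n$. Their areas and intrinsic metrics converge to those of $\Sigma$. Identify $\Sigma_n$ with the unit sphere by the radial projection. The great circles become central plane sections, so the values $L_0$ are uniformly bounded. Hence a subsequence of the geodesics found above converges to a closed curve in $\Sigma$. Under non-collapsing convergence of Alexandrov spaces, a limit of unit-speed geodesics is a quasigeodesic parametrized by length \cite[Section 5]{Pe}. Thus no length is lost in the limit.
\end{proof}

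\section{Hidden area}\label{hidden}

To prove Theorem~\ref{example}, we insert into an ellipsoid a very narrow and very long channel in place of a short geodesic segment. It adds a lot of area, but it hardly changes the directions of geodesics. Plugs with a similar purpose were built for Reeb flows in \cite{ABHS2}.

Choose an ellipsoid with three distinct semi-axes close to $1$, and denote its metric by $g_0$. By a theorem of Morse \cite[Chapter IX]{Mo}, if the semi-axes are close enough to $1$, then its only closed geodesics shorter than $7$ are the three principal ellipses. By Toponogov's theorem \cite{To}, a simple closed geodesic has length at most $2\pi/\sqrt{\min K}<7$. So the principal ellipses are the only simple closed geodesics.

Every other complete geodesic $\sigma$ has a transversal self-intersection. This is clear if $\sigma$ is closed. Otherwise, choose $t_n$ with $t_{n+1}\ge t_n+1$ such that $\sigma'(t_n)$ converges. For large $n$, the arc of $\sigma$ starting near $t_n$ is the normal graph of a small nonzero function $f_n$ over the arc $\sigma|_{[t_{n+1},\,t_{n+1}+7]}$. A subsequence of $f_n/\|f_n\|_{C^1}$ converges in $C^1$ to a nonzero solution of the Jacobi equation $f''+Kf=0$. This solution has a simple zero in $(0,7)$; hence the two arcs cross transversally.

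Choose a small closed convex ball $\Omega$ of radius $2r$, disjoint from the principal ellipses. In a slightly larger convex ball $\Omega'$, take Fermi coordinates along a diameter $\{x=0\}$, with the origin at the center. Then
\[g_0=dx^2+\frac{dy^2}{W_0(x,y)},\qquad W_0(0,y)=1.\]
Let $\varphi\colon\mathbb R\to[0,1]$ be a smooth function, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. For small $\eps>0$, replace $W_0$ by
\[W_\eps=W_0\cdot\bigl(1-(1-\eps^4)\cdot\varphi(x/\eps)\cdot\varphi(y/r)\bigr).\]
Make the symmetric change in the opposite ball $-\Omega$, and denote the resulting metric by $g_\eps$. The rectangle $|x|\le\eps/2$, $|y|\le r/2$ now has area about $r/\eps$. Thus the total area tends to infinity as $\eps\to0$.

Note that $0<W_\eps\le W_0$, and that $\partial_yW_\eps$ is bounded uniformly in $\eps$. For a unit-speed geodesic in $\Omega'$, the momentum $m=\dot y/W_\eps$ satisfies
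\begin{equation}\label{motion}
\dot x^2=1-W_\eps m^2,\qquad\dot m=-\tfrac12m^2\,\partial_yW_\eps.
\end{equation}
The \emph{state} of the geodesic consists of its position, its momentum and the sign of $\dot x$. A state is called \emph{regular} if $x\ne0$ or $|m|<1$. For $g_0$ it means that the geodesic does not run along $\{x=0\}$.

\begin{clm}\label{invisible}
Let $\eps_n\to0$, and let $\gamma_n$ be unit-speed geodesics of $g_{\eps_n}$.
\begin{enumerate}
\item[(a)] Suppose that their states at time $0$ converge to a regular state in $\Omega$. Let $\sigma$ be the $g_0$-geodesic with this initial state. Then $\gamma_n$ and their momenta converge uniformly to $\sigma$ and its momentum, on any compact time interval containing $0$ on which $\sigma$ stays in the interior of $\Omega'$.
\item[(b)] Suppose that $\gamma_n$ enter $\Omega$ with velocities converging to the initial velocity of the diameter $\{x=0\}$. Then for large $n$ they leave $\Omega$, with velocities converging to its final velocity. The arcs in between converge uniformly to the diameter after monotone reparametrizations.
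\end{enumerate}
\end{clm}

\begin{proof}
(a) Outside the strip $|x|\le\eps_n$ the metrics agree. In $\Omega'$, the geodesic $\sigma$ meets $\{x=0\}$ at most once, and at that point $|m|<1-\delta$ for some $\delta>0$. By \eqref{motion}, as long as $\gamma_n$ is in the strip and $|m|\le1-\delta/2$, the speed $|\dot x|$ has a positive lower bound, while $\dot m$ and $\dot y$ are bounded. These bounds are uniform for large $n$. Therefore $\gamma_n$ crosses the strip in time $O(\eps_n)$. During this time $m$ and $y$ change by $O(\eps_n)$, and $\dot x$ keeps its sign. The statement follows.

(b) We may assume that $m\to1$ at the entrance. Fix a small $\delta>0$. Suppose that, for infinitely many $n$, the geodesic $\gamma_n$ reaches $|x|=\delta$ or $m=1-\delta$ before leaving $\Omega$. A subsequence of the states at these moments converges to a regular state. Apply (a) backward in time. It shows that the entrance velocities converge to a vector tangent to a $g_0$-geodesic other than the diameter, a contradiction.

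So for large $n$ we have $|x|<\delta$ and $m>1-\delta$ all the way. Then $\dot y=W_{\eps_n}m$ has a positive lower bound, depending on $n$. Hence $\gamma_n$ leaves $\Omega$ near the other end of the diameter, and it can be parametrized by $y$. Since $\delta$ is arbitrary and the metrics agree near $\partial\Omega$, the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
It is sufficient to show that, for small $\eps$, no simple closed geodesic of $g_\eps$ meets $\Omega$. Indeed, by symmetry the same then holds for $-\Omega$. So every simple closed geodesic of $g_\eps$ is a geodesic of $g_0$, and these are exactly the three principal ellipses.

Assume that $\eps_n\to0$ and $\gamma_n$ is a simple closed geodesic of $g_{\eps_n}$ that meets $\Omega$. For large $n$ it cannot lie entirely in $\Omega$. Otherwise $m=0$ at a maximum point of $y$, and Claim~\ref{invisible}(a) shows that $\gamma_n$ leaves $\Omega$. Passing to a subsequence, we may assume that $\gamma_n(0)\in\partial\Omega$ and that $\gamma_n'(0)$ converges.

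Let $\sigma$ be the complete $g_0$-geodesic with the limit initial velocity. Apply Claim~\ref{invisible} to the consecutive passages of $\sigma$ through $\Omega$ and $-\Omega$. We find that any compact arc of $\sigma$ is a uniform limit of reparametrized arcs of $\gamma_n$.

Since $\sigma$ meets $\Omega$, it is not a principal ellipse. Hence it has two short arcs that cross transversally at an interior point. For large $n$, the corresponding arcs of $\gamma_n$ intersect, and neither of them contains an endpoint of the other. This is impossible for two arcs of a simple closed curve.
\end{proof}

\end{document}
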